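\documentclass{amsart}
\usepackage[margin=1.4in]{geometry}
\usepackage{amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\syp}{\mathfrak{sp}}
\newcommand{\spin}{\mathfrak{spin}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\mn}{\medskip\noindent}
\newcommand{\starbreak}{\vspace{12pt}\centerline{*\quad*\quad*}\vspace{6pt}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[teo]{Remark}

\title{On the frame flow conjecture of Kanai}
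\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The stable, unstable and flow directions of the frame flow of a closed negatively curved $n$-manifold, $n\geq 3$, span a H\"older distribution. Kanai's conjecture predicts that this distribution is differentiable only for locally symmetric metrics. We prove that if it is $C^1$, then the curvature is constant whenever $n$ is odd, or the frame flow is ergodic, or the metric is strictly $1/4$-pinched. The first two cases require no pinching. If it is $C^\infty$ and $n=4$ or $n=4k+2\geq 10$, we prove, with no further hypothesis, that the manifold is real or complex hyperbolic. The proof rests on the possible structure groups of spheres and on a positivity property of a Chern--Simons integral.
\end{abstract}

\maketitle

\section{Introduction}

The following problem goes back to M.~Kanai's 1993 paper \cite{Ka}.\footnote{The wording is ours. We follow \cite{Be} in calling it Kanai's conjecture.}

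\smallskip

{\em Let $M$ be a closed Riemannian manifold of negative sectional curvature and dimension $n\geq 3$. Let $\D$ be the sum of the stable, unstable and flow directions of its frame flow. If $\D$ is differentiable, must $M$ be locally symmetric? In particular, must the curvature be constant when $M$ is strictly $1/4$-pinched, or when its frame flow is ergodic?}

\medskip

The distribution $\D$ is always H\"older continuous, and for a locally symmetric space it is analytic, by homogeneity. Throughout, $M$ is connected and oriented and its metric is $C^\infty$.

The model for the conjecture is a theorem of Benoist, Foulon and Labourie \cite{BFL}, completed by Besson, Courtois and Gallot \cite{BCG}: {\em if the stable and unstable bundles of the geodesic flow of such an $M$ are $C^\infty$, then $M$ is locally symmetric.} The hypothesis above, however, concerns only a sum of bundles, and does not assume that the Anosov splitting of the geodesic flow is differentiable.

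The closest earlier result is due to Beaufort \cite{Be}. He proved in 2025 that the curvature is constant if $\D$ is $C^2$, the metric is strictly $1/4$-pinched, the frame flow is ergodic and $n\neq 4,8$. As for ergodicity, it holds for odd $n\neq 7$ by Brin and Gromov \cite{BG}. After the work of Ceki\'c, Lefeuvre, Moroianu and Semmelmann \cite{CLMS1}, H.~Zhang and S.~Zhang showed in the 2026 preprint \cite{ZZ} that {\em the frame flow of a closed, oriented, strictly $1/4$-pinched negatively curved manifold is ergodic.} For background on frame flows see \cite{Br2} and \cite{CLMS2}.

\smallskip

Here we remove from Beaufort's theorem the pinching, the two excluded dimensions and one derivative.

\mn{\bf Main theorem.} {\em Let $M$ be a closed negatively curved manifold of dimension $n\geq 3$ for which $\D$ is $C^1$. If $n$ is odd, or the frame flow is ergodic, or $M$ is strictly $1/4$-pinched, then $M$ has constant curvature.}

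\medskip

For even $n$ some hypothesis is needed, because of the complex hyperbolic manifolds. In half of the even dimensions we show that these are the only other smooth examples.

\mn{\bf Main theorem without ergodicity.} {\em Let $M$ be a closed negatively curved manifold of dimension $n=4$ or $n=4k+2\geq 10$ for which $\D$ is $C^\infty$. Then, up to scale, $M$ is real or complex hyperbolic.}

\begin{rmk}
For metrics with a non-ergodic frame flow we leave open the dimensions $n=6$ and $n=4k\geq 8$, as well as finite differentiability in the second theorem. The preprint \cite{ZZ} is used only to deduce the pinched case of the main theorem from the ergodic one.
\end{rmk}

As a by-product we obtain Brin's conjecture on holonomy and ergodicity for negatively curved manifolds with nonpositive curvature operator (Theorem \ref{thm:brin}).

\subsection{Outline of the proofs}
We follow the plan by which Bor, Hern\'andez Lamoneda, Jim\'enez-Desantiago and Montejano \cite{BHJM}, building on Gromov \cite{Gr}, attacked Banach's isometric conjecture. A field of linearly equivalent objects on a sphere reduces its structure group. Topology then forces the objects to be round, or at least `of revolution', and a separate geometric argument deals with the second possibility. In \cite{BHJM} the objects are the sections of a convex body. Here they are the values of the curvature of $\D$. Structure groups of spheres were first applied to frame flows in \cite{BG}, and $\D$ is treated as a connection in \cite{Ka} and \cite{Be}.

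We need some definitions. Let $\varphi_t$ be the geodesic flow on the unit tangent bundle $SM$, with generator $X$, contact form $\alpha$ and Anosov splitting $\ker\alpha=E^s\oplus E^u$. The {\em flip} is the map $\iota(v)=-v$. We call $\varphi_t$ {\em conformal} if it preserves a continuous conformal structure on $E^u$. We say that $\varphi_t$ is {\em of revolution} if there is a $C^\infty$, $d\alpha$-orthogonal splitting $\ker\alpha=\V\oplus\W$, invariant under $\varphi_t$ and $\iota$, such that:
\begin{enumerate}[\quad(R1)]
\item $\W$ has rank $2$ and $\R X\oplus\W$ is integrable;
\item $\varphi_t$ preserves a continuous conformal structure on $\V\cap E^u$;
\item at each point, the restriction of $\tau$ to $\V\cap E^u$ is zero or nondegenerate.
\end{enumerate}
Here $\tau:\Lambda^2\V\to\W$ is the tensor that assigns to two sections of $\V$ the $\W$-component of their bracket. The line $\W\cap E^u$ plays the role of the axis. The geometric part of the argument is the following.

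\begin{teo}\label{thm:rev}
If $n\geq 4$ and the geodesic flow is of revolution, then $M$ is locally symmetric.
\end{teo}

Now assume that $\D$ is $C^1$. The bundle $FM$ of oriented orthonormal frames is a principal $SO_{n-1}$-bundle over $SM$, and $\D$ is a connection on it, with continuous curvature $\Omega$. For a frame $q$ over $v$ and $x\in\so_{n-1}$, define an endomorphism $T_q(x)$ of $\ker\alpha_v$ by
$$d\alpha(T_q(x)a,b)=\la\Omega_q(a,b),x\ra .$$
We shall see in Section \ref{sec:rem} that $T_q(x)$ preserves $E^u_v$. We denote its restriction by $T^u_q(x)$. We shall also see that at almost every $q$ the values of $\Omega_q$ span the same subalgebra $\h_0\subset\so_{n-1}$, up to conjugation. Let $K\subset SO_{n-1}$ be the compact connected subgroup with Lie algebra $\kk=[\h_0,\h_0]$. Topology enters through the next lemma.

\begin{lema}\label{lema:key}
If $n\geq 4$, the structure group of $S^{n-1}$ can be reduced to $K$.
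\end{lema}

This gives no information on $S^2$, or on the parallelizable spheres $S^3$ and $S^7$. For these we use an integral formula. Write $\sigma_2(A)=\frac12((\tr A)^2-\tr A^2)$.

\begin{teo}\label{thm:cs}
Let $\{x_j\}$ be an orthonormal basis of $\so_{n-1}$. If $\D$ is $C^1$, then $\sum_j\sigma_2(T^u_q(x_j))$ is a positive constant. In particular $\h_0\neq 0$. If $n=3$, then also $\tr\, T^u_q(x_1)=0$.
\end{teo}

From these two results we derive the following.

\begin{teo}\label{thm:red}
\begin{enumerate}[(a)]
\item If $\D$ is $C^1$, and $n$ is odd or the frame flow is ergodic, then the geodesic flow is conformal.
\item If $\D$ is $C^\infty$, and $n=4$ or $n=4k+2\geq 10$, then the geodesic flow is conformal or of revolution.
\end{enumerate}
\end{teo}

Theorem \ref{thm:rev} is proved in Section \ref{sec:rev}, and the other three statements in Section \ref{sec:str}.

\starbreak

The two main theorems are assembled as follows. A theorem of Butler \cite{Bu}, which extends work of Kanai, Yue and Sadovskaya, states that {\em a closed negatively curved manifold of dimension $\geq 3$ has constant curvature if every periodic orbit of $\varphi_t$ has a single Lyapunov exponent on $E^u$.} A conformal flow has this property. Hence Theorem \ref{thm:red}(a) gives the odd and the ergodic cases of the main theorem, and \cite{ZZ} reduces the pinched case to the ergodic one. Under the hypotheses of the second theorem, $M$ is locally symmetric by Theorem \ref{thm:red}(b), Butler's theorem and Theorem \ref{thm:rev}. In those dimensions the only negatively curved symmetric spaces are the real and complex hyperbolic ones. \qed

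\section{Geodesic flows of revolution}\label{sec:rev}

In this section $n\geq 4$ and $\varphi_t$ is of revolution. We shall recover $E^s$ and $E^u$ from the smooth tensor $\tau$.

\subsection{Three preliminary lemmas}
The projections onto $\V$ and $\W$ are bounded and commute with $d\varphi_t$, so they preserve $E^s$ and $E^u$. Thus $\V=V^s\oplus V^u$ and $\W=W^s\oplus W^u$, with H\"older continuous summands. The form $d\alpha$ makes $V^s$ dual to $V^u$ and $W^s$ dual to $W^u$. In particular $W^s$ and $W^u$ are lines.

\begin{lema}\label{lema:types}
$\tau(V^u,V^u)\subset W^u$, $\tau(V^s,V^s)\subset W^s$ and $\tau(V^u,V^s)=0$.
\end{lema}

\begin{proof}
Since $\tau$ is bounded and invariant, $|d\varphi_t\tau(a,b)|\leq C|d\varphi_ta|\,|d\varphi_tb|$. This gives the two inclusions. If $a\in V^u$ and $b\in V^s$, the right side is bounded for $t\in\R$, by (R2) and duality. The only vector of $E^s\oplus E^u$ with a bounded orbit is $0$.
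\end{proof}

We denote the restrictions of $\tau$ to $V^u$ and $V^s$ by $\tau^u$ and $\tau^s$. The use of Stokes' theorem in the next proof is familiar from Hamenst\"adt's study of invariant $2$-forms \cite{Ha}.

\begin{lema}\label{lema:nonzero}
$\tau$ is not identically zero.
\end{lema}

\begin{proof}
Write $d\alpha=\omega_\V+\omega_\W$, where $\omega_\V$ has kernel $\R X\oplus\W$ and $\omega_\W$ has kernel $\R X\oplus\V$. Both forms are invariant, so $d\omega_\W=-d\omega_\V$ is annihilated by $X$.

Suppose that $\tau=0$. For sections $a,b$ of $\V$ and any $Y$ we have $d\omega_\W(a,b,Y)=-\omega_\W([a,b],Y)=0$. Likewise, by (R1), $d\omega_\V$ vanishes when two of its arguments lie in $\W$. Among three vectors of $\V\cup\W$ two lie in the same summand, so $\omega_\W$ is closed.

Since $n\geq 4$, every class in $H^2(SM;\R)$ is pulled back from $M$, and is therefore fixed by $\iota$. On the other hand, $\iota^*\alpha=-\alpha$ implies $\iota^*\omega_\W=-\omega_\W$. Hence $\omega_\W=d\gamma$ for some $1$-form $\gamma$. Put $m=n-1$. Then $\omega_\W^2=0$ and $(d\alpha)^m=m\,\omega_\W\wedge(d\alpha)^{m-1}$. By Stokes' theorem,
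$$\int\gamma\wedge(d\alpha)^m=\int\alpha\wedge\omega_\W\wedge(d\alpha)^{m-1}=\frac1m\int\alpha\wedge(d\alpha)^m\neq 0,$$
and also
$$\int\gamma\wedge(d\alpha)^m=m\int\gamma\wedge\omega_\W\wedge(d\alpha)^{m-1}=m\int\alpha\wedge\omega_\W^2\wedge(d\alpha)^{m-2}=0 .$$
This is a contradiction.
\end{proof}

\begin{lema}\label{lema:nowhere}
$\tau^u$ and $\tau^s$ are nondegenerate at every point.
\end{lema}

\begin{proof}
The flip exchanges $\tau^u$ and $\tau^s$, so by (R3) it suffices to show that $\tau^u$ has no zeros. By the previous two lemmas, $\{\tau^u\neq 0\}$ is a nonempty open invariant set. It has full measure, since $\varphi_t$ is ergodic.

Fix a Riemannian metric on $SM$. Give $V^u$ the metric in its invariant conformal class that has the induced volume element. Let $J_V(v,t)$ and $J_W(v,t)$ be the Jacobians of $d\varphi_t$ on $V^u$ and $W^u$. Then $f=\log|\tau^u|$ satisfies
$$f(\varphi_tv)-f(v)=\log J_W(v,t)-\tfrac{2}{n-2}\log J_V(v,t)$$
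almost everywhere, and the right side is a H\"older cocycle. By Liv\v{s}ic's theorem \cite{Li}, a measurable solution of such an equation over a volume preserving Anosov flow agrees almost everywhere with a continuous function. So the continuous function $|\tau^u|$ is bounded away from $0$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:rev}}
For $\ell\in\W_v^*$, let $P(\ell)$ be the determinant of the $2$-form $\ell\circ\tau$ on $\V_v$, relative to the volume defined by $d\alpha$. This is a $C^\infty$ function on $\W^*$, polynomial on each fiber. If $w^u$ and $w^s$ span $W^u_v$ and $W^s_v$, then Lemmas \ref{lema:types} and \ref{lema:nowhere} give
$$P(\ell)=c\,\ell(w^u)^{n-2}\,\ell(w^s)^{n-2},\qquad c\neq 0 .$$
In a local affine coordinate on the projectivization of $\W^*$, the annihilator of $W^u$ is therefore a continuous root of $P$ of multiplicity exactly $n-2$. It is a simple root of the $(n-3)$rd derivative of $P$, so it is $C^\infty$ by the implicit function theorem.

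Hence $W^u$ is $C^\infty$. If $\ell$ is a smooth local section of $\W^*$ with kernel $W^u$, then $\ell\circ\tau$ has kernel exactly $V^u$, so $V^u$ is $C^\infty$ too. Thus $E^u$ is $C^\infty$, and by the flip so is $E^s$. By the theorem of \cite{BFL} and \cite{BCG} quoted in the introduction, $M$ is locally symmetric. \qed

\section{Structure groups and the curvature of $\D$}\label{sec:str}

\subsection{A review of frame flows, and the proof of Lemma \ref{lema:key}}\label{sec:rem}
The frame flow $\Phi_t$ moves a frame $(e_0,\dots,e_{n-1})$ by parallel transport along the geodesic tangent to $v=e_0$. We denote its generator by $X$ as well. Its stable and unstable bundles are $SO_{n-1}$-invariant lifts of $E^s$ and $E^u$, so $\D$ is a $\Phi_t$-invariant principal connection.

We use the following theorem of Brin \cite{Br1} (see \cite{Lef} for the smoothness, and \cite[\S3]{CLMS1}). {\em There are a closed subgroup $H\subset SO_{n-1}$ and a smooth invariant principal $H$-subbundle $Q\subset FM$ on which $\Phi_t$ is ergodic for the natural smooth measure. The frame flow is ergodic if and only if $H=SO_{n-1}$.} The subbundle $Q$ is a union of stable and of unstable leaves, so $\D$ restricts to a connection on $Q$.

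Until the end of Section \ref{sec:cs} we assume that $\D$ is $C^1$. Since $\Omega$ is bounded and invariant, $|\Omega_q(a,b)|\leq C|d\varphi_ta|\,|d\varphi_tb|$ for all $t$. Letting $t\to\pm\infty$, we see that $\Omega$ is annihilated by $X$ and vanishes on $E^s\times E^s$ and $E^u\times E^u$. Hence $T_q(x)$ preserves $E^u$ and $E^s\simeq(E^u)^*$, and acts on $E^s$ by the transpose of $T^u_q(x)$. Moreover,
\begin{equation}\label{eq:equiv}
T_{\Phi_tq}(x)=d\varphi_t\,T_q(x)\,d\varphi_t^{-1},\qquad T_{qh}(x)=T_q(\Ad_hx).
\end{equation}

The span of the values of $\Omega_q$ is a measurable invariant function of $q\in Q$. It therefore equals a fixed subspace $\h_0\subset\h=\mathrm{Lie}(H)$ almost everywhere. This subspace is $\Ad_H$-invariant, so it is an ideal, the sum of the semisimple ideal $\kk=[\h_0,\h_0]$ and a central one. By continuity $\Omega$ takes values in $\h_0$ on all of $Q$. Note that $T^u_q$ is injective on $\h_0$ for almost every $q\in Q$.

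\begin{proof}[Proof of Lemma \ref{lema:key}]
Let $K'$ be the product of $K$ and the connected center of the identity component of $H$. It is a closed normal subgroup of $H$ whose Lie algebra contains $\h_0$. The connection induced on $Q/K'$ is thus flat, so $Q/K'$ has a section over the simply connected sphere $S_pM$, $p\in M$. The restriction of $FM$ to $S_pM$ is the oriented orthonormal frame bundle of this sphere, which therefore reduces to $K'$. The obstruction to reducing it further to $K$ lies in $\pi_{n-2}(K'/K)$. This group vanishes, since $K'/K$ is a torus and $n\geq 4$.
\end{proof}

\subsection{The symmetries of the curvature}
So far $K$ acts on $v^\perp$. The next lemma, an instance of Zimmer's algebraic hull construction \cite{Zi}, makes its Lie algebra act on $E^u$. This step requires no pinching.

\begin{lema}\label{lema:hull}
Let $\psi$ be a continuous $\varphi_t$-invariant tensor field on $\ker\alpha$, possibly zero. There is a set of full measure in $Q$ on which the maps $T^u_q:\h\to\End(E^u_v)$ are all conjugate to each other, and for each $q$ in this set there is an injective homomorphism $r:\kk\to\End(E^u_v)$ with
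\begin{equation}\label{eq:r}
[r(y),T^u_q(x)]=T^u_q([y,x])\qquad(x,y\in\kk).
\end{equation}
Moreover $r(\kk)$, acting on $\ker\alpha=E^u\oplus(E^u)^*$, annihilates $\psi_v$.
\end{lema}

\begin{proof}
Written in a basis of $E^u_v$, the pair $(T^u_q,\psi_v)$ is a vector in a fixed algebraic representation of $GL_{n-1}(\R)$. Its orbit is a $\Phi_t$-invariant function of $q$. Orbits of algebraic actions are locally closed, so they are separated by countably many invariant Borel sets \cite[\S2.1, \S3.1]{Zi}. By ergodicity the orbit is almost everywhere constant. Now let
$$G=\{(g,h)\in GL(E^u_v)\times H\ |\ g\psi_v=\psi_v,\ \ gT^u_q(x)g^{-1}=T^u_q(\Ad_hx)\text{ for all }x\in\h\}.$$
By \eqref{eq:equiv} and Fubini's theorem, for almost every $q$ the image of $G$ in $H$ is a subgroup of full measure, hence all of $H$. The Lie algebra of $G$ then maps onto $\h$. By Levi's theorem this map has a section over the semisimple algebra $\kk$, and we let $r$ be the first component of the section. If $r(y)=0$, then \eqref{eq:r} and the injectivity of $T^u_q$ on $\kk$ show that $y$ is central in $\kk$, so $y=0$.
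\end{proof}

We call such frames $q$ {\em generic}. Since $\kk$ is compact and semisimple, $r(\kk)$ preserves an inner product. Next we pass from generic frames to all frames.

\begin{lema}\label{lema:field}
Let $\lf\neq 0$ be an $\Ad_H$-invariant ideal of $\kk$, and let $q$ and $r$ be as in Lemma \ref{lema:hull}. Suppose that $E^u_v=V\oplus W$, where $r(\lf)$ is irreducible on $V$ and zero on $W$. Suppose also that $T^u_q(\lf)=r(\lf)c$, where $c$ commutes with $r(\lf)$, is invertible on $V$ and vanishes on $W$. Then $V$, $W$, the algebra $r(\lf)$ and its invariant conformal structure on $V$ are determined by $T^u_q|_\lf$. They extend to continuous $\varphi_t$-invariant fields on $SM$, of constant linear type.
\end{lema}

\begin{proof}
Take an $r(\lf)$-invariant inner product. On $V$ it is unique up to scale, and by Schur's lemma $c$ is a similarity of $V$. Let $\{y_i\}$ be an orthonormal basis of $\lf$ and put $Z=\sum T^u_q(y_i)^2$. On $V$, the operator $Zc^{-2}$ is a nonzero sum of squares of skew-symmetric operators, and it commutes with $r(\lf)$ by \eqref{eq:r}. So it is a negative scalar. It follows that $V=\mathrm{im}\,Z$, $W=\ker Z$ and, on $V$,
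$$r(\lf)=[T^u_q(\lf),T^u_q(\lf)]\,Z^{-1}.$$
These formulas involve only $T^u_q|_\lf$, and they are unchanged when $q$ is replaced by $qh$, $h\in H$.

The operators in $T^u_q(\lf)$ are normal, so together they act semisimply. The conjugacy class of a semisimple tuple of complex matrices is closed \cite{Ar}. The same holds over $\R$, because real tuples that are conjugate over $\C$ are conjugate over $\R$. Since generic frames are dense, $T^u_{q'}|_\lf$ is conjugate to $T^u_q|_\lf$ for {\em every} $q'\in Q$. The formulas above therefore define fields of constant type on $SM$. They are continuous because all the ranks involved are constant, and invariant by \eqref{eq:equiv}. The same is then true of the unique conformal structure on $V$ preserved by $r(\lf)$.
\end{proof}

The hypothesis on $T^u_q(\lf)$ will be checked with the following fact.

\begin{lema}\label{lema:rep}
Let $(\lf,V)$ be one of $(\so_d,\R^d)$ with $d\geq 5$, $(\su_d,\C^d)$ with $d\geq 3$, $(\syp_d,\HH^d)$ with $d\geq 2$, $(\spin_7,\R^8)$ or $(\spin_9,\R^{16})$. Then every nonzero equivariant linear map $\lf\to\End_\R(V)$ has the form $x\mapsto xc$, where $c$ is invertible and commutes with $\lf$.
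\end{lema}

\begin{proof}
The commutant of $\lf$ is a division algebra of dimension $1,2,4,1,1$ respectively. It suffices to see that this is also the multiplicity of $\lf$ in $\End_\R(V)$. In the first three cases $\End_\R(V)$ is
$$\R\oplus S^2_0\oplus\so_d,\qquad \C\oplus(\su_d\otimes\C)\oplus S^2\C^d\oplus\Lambda^2\C^d,\qquad(\R\oplus\Lambda^2_0\oplus\syp_d)\otimes\HH .$$
In the last two, its irreducible summands have dimensions $1,7,21,35$ and $1,9,36,84,126$.
\end{proof}

\begin{lema}\label{lema:round}
If $n\geq 4$ and $K=SO_{n-1}$, or $n=7$ and $K=SU_3$, then $\varphi_t$ is conformal.
\end{lema}

\begin{proof}
Let $q$ be generic. In the first case $r(\kk)$ is, for dimension reasons, the full orthogonal algebra of an inner product on $E^u_v$. Then $\End(E^u_v)=\R\oplus S^2_0\oplus r(\kk)$, where $S^2_0$ is irreducible and has larger dimension than $\kk$. By \eqref{eq:r} and injectivity, $T^u_q(\kk)=r(\kk)$. In the second case $E^u_v\simeq\C^3$, the only faithful real $6$-dimensional representation of $\su_3$, and Lemma \ref{lema:rep} gives $T^u_q(\kk)=r(\kk)c$. In both cases Lemma \ref{lema:field} applies, with $\lf=\kk$ and $W=0$.
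\end{proof}

\subsection{Proof of Theorem \ref{thm:red}a (the conformal case)}
We use Theorem \ref{thm:cs}, whose proof is postponed to Section \ref{sec:cs}.

\mn{\bf The case of odd $n\geq 5$.} By Leonard \cite{Leo}, the structure group of the even-dimensional sphere $S^{n-1}$ has no reduction to a proper closed subgroup of $SO_{n-1}$, unless $n=7$ and the subgroup is conjugate into $U_3$ (see \cite[Proposition 3.1]{CLMS2}). So by Lemma \ref{lema:key} either $K=SO_{n-1}$, or $n=7$ and the semisimple group $K$ lies in $SU_3$. The proper connected semisimple subgroups of $SU_3$ act reducibly on $\R^6$. But $TS^6$ has no proper nonzero subbundle, because its Euler class is nonzero. Thus $K=SU_3$ in the second case. Now apply Lemma \ref{lema:round}.

\mn{\bf The case of even $n$.} By ergodicity $H=SO_{n-1}$. By Theorem \ref{thm:cs}, $\h_0$ is a nonzero ideal of the simple algebra $\so_{n-1}$. So $K=SO_{n-1}$, and Lemma \ref{lema:round} applies again.

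\mn{\bf The case $n=3$.} Since $SO_2$ is abelian, $T^u(x_1)$ is a continuous invariant endomorphism of the plane bundle $E^u$. By Theorem \ref{thm:cs} it has zero trace and positive determinant. A multiple of it is therefore an invariant complex structure, which defines an invariant conformal structure. \qed

\subsection{Proof of Theorem \ref{thm:red}b (the case of revolution)}
The topological input is Theorem 1.6 of \cite{BHJM}: {\em if the structure group of $S^{4k+1}$, $k\geq1$, reduces to a closed connected group $G\subsetneq SO_{4k+1}$, then either $G$ is conjugate to a subgroup of $SO_{4k}$ that is transitive on $S^{4k-1}$, or $4k+1=133$ and $G$ lies in the adjoint group of $E_7$.} A small refinement of the dimension count of \cite{CC}, which is used there, disposes of the exception.

\begin{lema}\label{lema:e7}
The structure group of $S^{133}$ cannot be reduced to the adjoint group of $E_7$.
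\end{lema}

\begin{proof}
Otherwise the characteristic map of $S^{133}$ is homotopic to $\Ad\circ f$, where $f$ is a smooth map from $S^{132}$ to the simply connected group $E_7$. Since $\dim E_7=133$, the image of $f$ lies in the complement $Y$ of a point. The group $E_7$ is $2$-connected, so Poincar\'e duality gives $H^j(Y;A)=0$ for all $j\geq 131$ and all abelian groups $A$. The Stiefel manifold $SO_{133}/SO_{131}$ is $130$-connected, so every map from $Y$ to it is null homotopic. By homotopy lifting, $\Ad|_Y$ deforms into $SO_{131}$. Then $S^{133}$ has two independent vector fields, contrary to \cite[\S27]{St}.
\end{proof}

By Lemma \ref{lema:round} we may assume that $K\neq SO_{n-1}$. We show that $\varphi_t$ is then of revolution. Since $n$ is even, the flip lifts to the map $q\mapsto -q$ of $FM$. This map commutes with $SO_{n-1}$ and reverses $\Phi_t$, so it preserves $\D$ and $\Omega$.

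\mn{\bf The case $n=4k+2\geq 10$.} By Lemmas \ref{lema:key} and \ref{lema:e7}, we may take $K\subset SO_{4k}$, transitive on $S^{4k-1}$. By the classification of such groups \cite[7.13]{Bes}, $\kk$ has exactly one simple ideal $\lf$ of dimension greater than $3$. It is $\so_{4k}$, $\su_{2k}$, $\syp_k$, $\spin_7$ (for $k=2$) or $\spin_9$ (for $k=4$). Being unique, $\lf$ is $\Ad_H$-invariant.

Up to automorphisms, the nontrivial irreducible real representations of $\lf$ of dimension at most $4k+1$ are the given one on $\R^{4k}$ and the vector representations of
$$\syp_2=\so_5,\quad\su_4=\so_6,\quad\spin_7\quad(k=2),\qquad\spin_9\quad(k=4).$$
Each of these has dimension greater than $(4k+1)/2$ and smaller than $\dim\lf$. So at a generic frame $E^u_v=V\oplus W$, where $V$ is one of these representations and $W$ is trivial. Also, every copy of $\lf$ in $\End(E^u_v)$ lies in $\End(V)$. By \eqref{eq:r} and Lemma \ref{lema:rep}, the hypotheses of Lemma \ref{lema:field} hold, and $V$ extends to a continuous subbundle of $E^u$. The projection $SM\to M$ identifies $E^u|_{S_pM}$ with $TS^{4k+1}$, which has no subbundle of rank $2,\dots,4k-1$ \cite[\S27.18]{St}. Hence $\dim V=4k$ and $\dim W=1$.

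Let $\V$ be the sum of the images, and $\W$ the common kernel, of the operators $T_q(x)$, $x\in\lf$, $q\in Q$. They have constant rank, so they are $C^\infty$ subbundles of $\ker\alpha$. They are complementary, $d\alpha$-orthogonal and $\varphi_t$-invariant, with $\V\cap E^u=V$ and $\W$ of rank $2$. At a generic frame $\lf$ is determined by the span of the values of $\Omega$. Since the flip preserves $\Omega$, it preserves $\V$ and $\W$. We check the three conditions.

\smallskip
(R1) The bundle $\R X\oplus\W$ is the kernel of the $\lf$-component $\Omega^\lf$ of $\Omega|_Q$. If $a,b$ are horizontal lifts of sections of this kernel and $Y$ is horizontal, the Bianchi identity gives $0=d\Omega^\lf(a,b,Y)=-\Omega^\lf([a,b],Y)$. So the kernel is integrable.

(R2) This is part of Lemma \ref{lema:field}.

(R3) Apply Lemma \ref{lema:hull} again, now with $\psi=\tau$. The analysis above applies to the new homomorphism $r$, and by Lemma \ref{lema:field} it yields the same $V$, $W$ and $r(\lf)$. So $r(\lf)$ annihilates $\tau$ at almost every point, and by continuity at every point. The kernel of the restriction of $\tau$ to $V$ is then $r(\lf)$-invariant, hence equal to $0$ or $V$.

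\mn{\bf The case $n=4$.} By Theorem \ref{thm:cs}, $\h_0=\R z$ is a line in $\so_3$. It determines an axis of rotation in each $v^\perp$, depending smoothly on $v$. The axes at $v$ and $-v$ coincide, since the flip preserves $\Omega$. On a sphere $S_pM$ the axes are spanned by a unit vector field $u$, and $u(-v)=\pm u(v)$ with a constant sign.

We now use the degree of the axis map, as in \cite{BHJM}. Since $u(v)\perp v$, the map $u:S^3\to S^3$ is homotopic to the identity. A map that factors through $\R P^3$ has even degree, so $u(-v)=-u(v)$. Thus the pairs $(v,u(v))$ and $(-v,u(-v))$ induce the same orientation on the plane orthogonal to them.

Consequently, there are frames $q,q'\in Q$ over $v$ and $-v$ in which $z$ represents the same infinitesimal rotation of $v^\perp$. The flip preserves $\Omega$ and reverses $d\alpha$, so $T_{q'}(z)$ is conjugate to $-T_q(z)$. By ergodicity, the characteristic polynomial of $T_q(z)$ is constant on $Q$. It is the square of that of $T^u_q(z)$, so the eigenvalues of $T^u_q(z)$ are constants of the form $0,\lambda,-\lambda$. Theorem \ref{thm:cs} says that $-\lambda^2>0$.

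Let $\V$ and $\W$ be the image and kernel of $T_q(z)$. As before, they form a smooth $d\alpha$-orthogonal splitting, invariant under $\varphi_t$ and $\iota$, and (R1) follows from the Bianchi identity. On the plane $\V\cap E^u$ a multiple of $T_q(z)$ is a complex structure, defined on $SM$ up to sign, which gives (R2). Condition (R3) holds automatically on a plane. \qed

\subsection{The Chern--Simons integral}\label{sec:cs}
Here we prove Theorem \ref{thm:cs}, by comparing $\D$ with the Levi-Civita connection.

Put $m=n-1$ and let the indices $a,b,i,j$ run from $1$ to $m$. On $FM$ we have the canonical forms $\theta_0=\alpha,\theta_1,\dots,\theta_m$, the forms $\eta_i=\la\nabla e_0,e_i\ra$, and the Levi-Civita connection $\omega^0_{ab}=\la\nabla e_a,e_b\ra$ of $FM\to SM$. Write $R_{ijab}=\la R(e_i,e_j)e_a,e_b\ra$. With this convention, negative curvature implies that $R_{abab}>0$ for $a\neq b$, and that the matrix $N=(R_{0i0j})$ is positive definite. The structure equations give
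$$d\alpha=\sum_i\eta_i\wedge\theta_i,\qquad L_X\theta_i=\eta_i,\qquad L_X\eta_i=\sum_jN_{ij}\theta_j,\qquad L_X\omega^0_{ab}=F_{ab}:=\sum_iR_{0iab}\,\theta_i ,$$
and the curvature of $\omega^0$ is
$$\Omega^0_{ab}=-\eta_a\wedge\eta_b+\sum_{i<j}R_{ijab}\,\theta_i\wedge\theta_j+\alpha\wedge F_{ab}.$$
We use the inner product $\la x,y\ra=\sum_{a<b}x_{ab}y_{ab}$ on $\so_m$ and the volume form $\mu=\alpha\wedge(d\alpha)^m/m!$ on $SM$.

The connection form of $\D$ is $\omega^0+\beta$, where $\beta$ is $C^1$, horizontal and vanishes on $X$. Write $\beta_{ab}=\sum_i(A^i_{ab}\eta_i+B^i_{ab}\theta_i)$, and regard $A_{ab}$, $B_{ab}$ and $F_{ab}$ as vectors in $\R^m$. The invariance of $\D$ means that $L_X\beta_{ab}=-F_{ab}$, that is,
$$XA_{ab}=-B_{ab},\qquad XB_{ab}+NA_{ab}=-F_{ab}.$$
Take the inner product of the second equation with $A_{ab}$, sum, and integrate by parts along the flow. This gives
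\begin{equation}\label{eq:energy}
-\int\sum_{a<b}\la A_{ab},F_{ab}\ra\,\mu=\int\sum_{a<b}\bigl(|B_{ab}|^2+\la NA_{ab},A_{ab}\ra\bigr)\,\mu=:\mathcal E\geq 0 .
\end{equation}

By the transgression formula \cite{CS}, $\la\Omega\wedge\Omega\ra-\la\Omega^0\wedge\Omega^0\ra=d\Gamma$, where $\Gamma$ is the sum of $\la\beta\wedge(\Omega+\Omega^0)\ra$ and a term cubic in $\beta$. Hence
\begin{equation}\label{eq:stokes}
\int\alpha\wedge(d\alpha)^{m-2}\wedge\bigl(\la\Omega\wedge\Omega\ra-\la\Omega^0\wedge\Omega^0\ra\bigr)=\int(d\alpha)^{m-1}\wedge\Gamma .
\end{equation}
Both sides of \eqref{eq:stokes} are continuous in $\beta$ for the $C^1$ topology, so the formula extends from smooth connections to $C^1$ ones.

A form of top degree that is annihilated by $X$ is zero, and $X$ annihilates $d\alpha$, $\beta$ and $\Omega$. So the only part of $\Gamma$ that contributes is $\sum_{a<b}\beta_{ab}\wedge\alpha\wedge F_{ab}$. The three integrands in \eqref{eq:stokes} are therefore
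\begin{align*}
(d\alpha)^{m-1}\wedge\Gamma&=-(m-1)!\,\sum_{a<b}\la A_{ab},F_{ab}\ra\,\mu,\\
\alpha\wedge(d\alpha)^{m-2}\wedge\la\Omega^0\wedge\Omega^0\ra&=2\,(m-2)!\,\sum_{a<b}R_{abab}\,\mu,\\
\alpha\wedge(d\alpha)^{m-2}\wedge\la\Omega\wedge\Omega\ra&=2\,(m-2)!\,\sum_j\sigma_2(T^u(x_j))\,\mu ,
\end{align*}
where the last one is computed in dual bases of $E^u$ and $E^s$. Together with \eqref{eq:energy}, this yields
$$\int\sum_j\sigma_2(T^u(x_j))\,\mu=\int\sum_{a<b}R_{abab}\,\mu+\frac{m-1}{2}\,\mathcal E>0 .$$
The integrand on the left is a continuous $\varphi_t$-invariant function on $SM$, hence a constant. This proves the first assertion.

If $n=3$, then $\Omega=\Omega^0+d\beta$ is an ordinary $2$-form, and $\alpha\wedge d\alpha\wedge\Omega=\tr\,T^u(x_1)\,\mu$. We have $\alpha\wedge d\alpha\wedge\Omega^0=0$ pointwise, and $\int\alpha\wedge d\alpha\wedge d\beta=\int(d\alpha)^2\wedge\beta=0$ because $\beta(X)=0$. So the constant $\tr\,T^u(x_1)$ is zero. \qed

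\subsection{A by-product on ergodicity}
Brin conjectured that the frame flow is ergodic whenever the holonomy group of $M$ is $SO_n$ \cite[Conjecture 2.9]{Br2}. Structure groups of spheres also give the following case of his conjecture. It involves no pinching and no assumption on $\D$.

\begin{teo}\label{thm:brin}
Let $M$ be a closed negatively curved manifold of dimension $n\geq 3$, with nonpositive curvature operator and holonomy group $SO_n$. Then its frame flow is ergodic.
\end{teo}

\begin{proof}
Suppose not. After passing to a finite cover, $H\subsetneq SO_{n-1}$ is connected \cite[Lemma 3.3]{CLMS1}. It is a structure group of $S^{n-1}$, so it acts reducibly or is conjugate into $U_3\subset SO_6$, $G_2\subset SO_7$ or $E_7\subset SO_{133}$ \cite[Proposition 3.1]{CLMS2}. In each case $H$ fixes a nonzero $p$-form with $0<p<n-1$. This gives a smooth, nowhere zero section $u(v)\in\Lambda^pv^\perp$ over $SM$ that is parallel along geodesics.

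We add the twisted Pestov identity \cite{GPSU} to Bochner's formula. Regard $u$ as a section of the bundle over $M$ with fibers $C^\infty(S_yM,\Lambda^pT_yM)$, with the $L^2$ product and the Levi-Civita connection. In an orthonormal basis $e_1,\dots,e_n$ of $T_yM$, put $u_i=\nabla_iu$. Then $\sum v_iu_i=0$. The infinitesimal rotation $\xi_{ij}$ that takes $e_i$ to $e_j$ acts on the fiber by $L_{ij}+S_{ij}$, where
$$L_{ij}=v_j\partial_{v_i}-v_i\partial_{v_j},\qquad S_{ij}=e_j\wedge i_{e_i}-e_i\wedge i_{e_j}.$$
For $P=L$ or $P=S$, integration by parts gives
\begin{equation}\label{eq:weitz}
\int_M\sum_{i,j}\la P_{ij}u_i,u_j\ra=-\int_M\sum_{i<j}\la R(e_i,e_j)u,P_{ij}u\ra .
\end{equation}
Differentiating $\sum v_iu_i=0$ in $v$ shows that the left integrand is $|\nabla u|^2$ for $P=L$. For $P=S$ it is $|\sum e_i\wedge u_i|^2+|\sum i_{e_i}u_i|^2-|\nabla u|^2$. The sum of the two identities is therefore
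$$\int_M\Bigl(\bigl|\textstyle\sum e_i\wedge u_i\bigr|^2+\bigl|\sum i_{e_i}u_i\bigr|^2\Bigr)=-\displaystyle\int_M\sum_{i<j,\ k<l}R_{ijkl}\la\xi_{kl}u,\xi_{ij}u\ra .$$
In our sign convention, the hypothesis says that the matrix $(R_{ijkl})$ on $\Lambda^2$ is positive semidefinite. Both sides must then vanish, which forces $R(e_i,e_j)u=\sum_{k<l}R_{ijkl}\,\xi_{kl}u=0$. Now \eqref{eq:weitz} with $P=L$ gives $\nabla u=0$. So $u$ is invariant under the holonomy group $SO_n$, and $u(v)$ is fixed by $SO(v^\perp)$. This is impossible for a nonzero form of degree $0<p<n-1$.
\end{proof}

\end{document}
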